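\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem \ref{main}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{Simple graded Lie superalgebras of finite growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a simple $\Z$-graded Lie superalgebra of finite growth is finite-dimensional, a superalgebra of polynomial vector fields, a twisted loop superalgebra, or one of an explicit list of superalgebras of vector fields on a supercircle. This extends Mathieu's theorem to Lie superalgebras. The proof needs only subexponential growth, so intermediate growth does not occur.
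\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

The classification of finite-growth contragredient Lie superalgebras \cite{K78,L89,HS07,H10} is one case of a larger problem: to find all simple $\Z$-graded Lie superalgebras of finite growth, with no Cartan matrix given. For Lie algebras this problem goes back to Kac \cite{K68} and was solved by Mathieu \cite{M86,M92}. The answer consists of the finite-dimensional simple algebras, the algebras of Cartan type, the twisted loop algebras and the Witt algebra. It has long been conjectured that Lie superalgebras fall into the four analogous classes (see \cite{KL89,BKLS,LS}). We prove this here.

We work over $\C$. A \emph{graded} Lie superalgebra $L=\oplus_{n\in\Z}L_n$ always has finite-dimensional components. It is \emph{graded simple} if it is not abelian and has no nonzero proper graded ideals. It has \emph{finite growth} if $\dim L_n$ is bounded by a polynomial in $|n|$. It has \emph{exponential growth} if $\limsup_{|n|\to\infty}(\dim L_n)^{1/|n|}>1$, and \emph{subexponential growth} otherwise. A graded space is \emph{two-sided} if the set of degrees of its nonzero components is bounded neither above nor below.

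A \emph{twisted loop superalgebra} is $\oplus_n\mathfrak{s}_{\bar n}\otimes t^n$, where $\mathfrak{s}$ is a finite-dimensional simple Lie superalgebra with a $\Z/p$-grading. Let $\mathcal{O}_N=\C[t,t^{-1}]\otimes\Lambda(\theta_1,\dots,\theta_N)$. We call a Lie superalgebra \emph{stringy} if it is the second derived algebra of one of the following:
\begin{itemize}
\item $\Der\mathcal{O}_N$, for $N\geq0$;
\item the derivations preserving the volume form $t^{\gamma}[dt|d\theta]$, for $\gamma\in\C$, $N\geq2$;
\item the derivations preserving $t^{-1}(1+\theta_1\cdots\theta_N)[dt|d\theta]$, for even $N\geq2$;
\item the derivations preserving, up to a factor, one of the contact forms
\[
dt+t\sum_{i\leq N}\theta_id\theta_i,\qquad dt+t\sum_{i<N}\theta_id\theta_i+\theta_Nd\theta_N\qquad(N\geq1);
\]
\item the Cheng--Kac superalgebra $CK_6\subset\Der\mathcal{O}_6$ \cite{ChK}.
\end{itemize}
These are the superconformal algebras of \cite{KL89,ChK}, together with the circle versions of the conformal superalgebras $\tilde S_N$ of \cite{FK}.

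\begin{maintheorem}
Let $L$ be a graded simple Lie superalgebra of subexponential growth. Then one of the following holds.
\begin{enumerate}
\item $L$ is finite-dimensional and simple.
\item $L$ is infinite-dimensional and, up to reversing the grading, $L_n=0$ for $n\ll0$. In this case $L$ is a transitive superalgebra of polynomial vector fields in finitely many variables, and $\prod L_n$ is a simple linearly compact Lie superalgebra.
\item $L$ is a twisted loop superalgebra.
\item $L$ is isomorphic to a stringy superalgebra.
\end{enumerate}
In particular, every graded simple Lie superalgebra has either finite or exponential growth.
\end{maintheorem}

The superalgebras in (1) and (2) are the subject of Kac's papers \cite{K77,K98}, and we add nothing to their description. Our result is the classification of all the others. Modulo the center, the derived algebras of the affine superalgebras and of $S(1,2,\alpha)$ in \cite{H10} belong to (3) and (4), respectively.

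Earlier work on two-sided superalgebras assumes additional structure: a Cartan matrix in the papers cited above, conditions on $L_{-1}\oplus L_0\oplus L_1$ in \cite{C02}, a Jordan superalgebra with bounded components in \cite{KMZ}, and mutually local fields in \cite{FK}. The Kac--van de Leur conjecture \cite{KL89,MMZ} is the case of bounded components and a Virasoro subalgebra. It was recently proved by Chen, Liu and Yang \cite{CLY}, who also relax the growth condition. We assume neither a Virasoro subalgebra, nor a torus, nor finite generation. We do not use Mathieu's theorem. The classification results that we use are the list of finite-dimensional simple Lie superalgebras and the facts on linearly compact superalgebras of growth one stated in Theorem~\ref{cited}.

In Sections~\ref{sgrowth}--\ref{scircle}, $L$ is two-sided and finitely generated. In Section~\ref{sgrowth} we show that $\dim L_n$ is bounded unless the growth is exponential. The point is that the rank of the bracket from degrees near $N$ and $-N$ into a fixed range of degrees is essentially squared when $N$ is doubled. In Section~\ref{sdiff} we realize a superalgebra with bounded components by differential operators of bounded order, using a module with quasi-polynomial traces. In Section~\ref{scircle} we identify the image. In Section~\ref{sfg} we prove that finite generation is automatic.

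The idea of forcing growth from brackets between opposite degrees is due to Kac \cite{K68}. The coadjoint module and operators on the circle are also tools in Mathieu's work. The use of a linearly compact superalgebra with a surjective derivation follows \cite{FK}, and the approximation in Section~\ref{sfg} is modelled on Kegel covers of locally finite simple groups.

\section{Preliminaries}
\subsection{Graded modules}

Subspaces, ideals and modules are $\Z_2$-graded, and \emph{homogeneous} refers to both gradings. We put $V_b=\oplus_{|n|\leq b}L_n$ and $M[j]_k=M_{k+j}$. Let $U$ be the enveloping algebra of $L$ with the parity operator $\epsilon$ adjoined in degree zero, so that supermodules are just $U$-modules.

For a finite interval $J\subset\Z$, the \emph{window} $M_J=\oplus_{k\in J}M_k$ of a graded module is a module over the matrix algebra $A_J=\oplus_{i,j\in J}U_{i-j}$. We use the following standard facts about graded modules with finite-dimensional components over an algebraically closed field.
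\begin{itemize}
\item If $M$ is graded simple and $M_J\neq0$, then $M_J$ is a simple $A_J$-module which determines $M$, and $A_J$ maps onto $\End M_J$.
\item For any $M$, the composition factors of $M_J$ are the nonzero windows of the graded simple subquotients of $M$.
\end{itemize}
In particular, graded simplicity is preserved by field extensions. If $L$ is graded simple, then for each $b$ there is a finite-dimensional $B\subset U$ such that
\begin{equation}\label{gen}
V_b\subset Bg\quad\text{for every nonzero homogeneous }g\in V_b .
\end{equation}

For a subalgebra $\p$ of finite codimension, put $\p^0=\p$ and $\p^{j+1}=\{x\in\p^j\mid[x,L]\subset\p^j\}$. These subspaces have finite codimension, $[\p^i,\p^j]\subset\p^{i+j}$, and $\cap_j\p^j$ is the largest ideal contained in $\p$.

\subsection{Loop superalgebras and finite depth}

\begin{lemma}\label{loop}
A graded simple Lie superalgebra $L$ is simple or is a twisted loop superalgebra.
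\end{lemma}
\begin{proof}
If the nonzero $L_n$ are pairwise non-isomorphic $U_0$-modules, then every ideal is graded, so $L$ is simple. Otherwise the adjoint module has an automorphism $\theta$ of positive degree $p$; take $p$ minimal. Then $\mathfrak{s}=L/(\theta-1)L$ is a finite-dimensional $\Z/p$-graded Lie superalgebra and $L\cong\oplus\mathfrak{s}_{\bar n}\otimes t^n$. The nonzero components of $\mathfrak{s}$ are pairwise non-isomorphic $U_0$-modules, so its ideals are graded, and $\mathfrak{s}$ is simple.
\end{proof}

\begin{lemma}\label{depth}
If $L$ is graded simple and not two-sided, then it satisfies (1) or (2) of the main theorem and has finite growth.
\end{lemma}
\begin{proof}
As in Lemma~\ref{loop}, $L$ and its graded dual are simple modules. Suppose that $L$ is infinite-dimensional and bounded below. Then $L_{<0}\neq0$, since otherwise all $L_{\geq n}$ are ideals. The graded dual of $U(L)/U(L)L_{\geq0}$ is a polynomial superalgebra on finitely many variables of positive degree, and $L$ acts on it faithfully and transitively by derivations. Closed ideals of $\prod L_n$ correspond to submodules of the graded dual of $L$, so $\prod L_n$ is simple.
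\end{proof}

\subsection{Finitely generated superalgebras}

Suppose that $L$ is generated by $V=V_c$. Let $V^+$ and $V^-$ be the parts of $V$ of positive and negative degree. Let $B_\ell\subset U$ be the span of the words of length at most $\ell$ in $V$. The Leibniz rule gives $B_\ell[x,y]\subset[B_\ell x,B_\ell y]$ and $[x,B_\ell y]\subset B_\ell[B_\ell x,y]$.

\begin{lemma}\label{window}
\emph{(a)} If $|J|\geq2c$, then the algebra $A_J$ is finitely generated.

\emph{(b)} A graded simple module cannot vanish in $c$ consecutive degrees and be nonzero on both sides of them.

\emph{(c)} If $L$ is graded simple and two-sided, then no nonzero element of $L$ commutes with $V^+$ or with $V^-$, and $L=[V^+,L]=[V^-,L]$.
\end{lemma}
\begin{proof}
In a word in $V$, a letter of positive degree can be moved past a letter of non-positive degree modulo shorter words, because their bracket lies in $V$.

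(a) Take a word leading from degree $j\in J$ to degree $i\in J$. Reorder it by using a positive letter whenever the current degree is in the lower half of $J$, and a non-positive one otherwise. Once one kind of letter is exhausted, the degree moves monotonically to $i$. So the new word stays in $J$, and (a) follows by induction on the length.

(b) The part of the module on either side of the gap is a submodule.

(c) By reordering, a homogeneous vector killed by $V^+$ generates a module which is bounded above. Apply this and the analogous statement for $V^-$ to $L$ and to its graded dual.
\end{proof}

\section{Growth of two-sided superalgebras}\label{sgrowth}

In Sections~\ref{sgrowth}--\ref{scircle}, $L$ is graded simple, two-sided and generated by $V=V_c$. For $b\geq c$, let $r_b(N)$ be the rank of the map
\[
L_N\to\Hom\Big(\bigoplus_{|l+N|\leq b}L_l,\;V_b\Big),\qquad x\mapsto\ad x .
\]

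\subsection{Unbounded rank}

\begin{lemma}\label{three}
There is an $\ell$ such that $B=B_\ell$ has the following property. Let $(x_a,y_a)$, $a=1,2,3$, be pairs of homogeneous elements whose degrees do not depend on $a$. Suppose that $[Bx_a,By_{a'}]=0$ for $a\neq a'$, and that $0\neq[[e,x_a],[e',y_a]]\in V$ for some homogeneous $e,e'\in V$ and all $a$. Then for some $a\neq a'$ there are homogeneous $z\in[Bx_a,Bx_{a'}]$ and $w\in[By_a,By_{a'}]$ with $0\neq[z,w]\in V$.
\end{lemma}
\begin{proof}
Otherwise, choose a counterexample for each $\ell$ and pass to a non-principal ultrapower of $L$. It contains $L_K=L\otimes K$, where $K$ is the ultrapower of $\C$. Let $X_a$ and $Y_a$ be the $L_K$-submodules generated by the classes of $x_a$ and $y_a$. Then $[X_a,Y_a]$ is a nonzero graded ideal of $L_K$, so it equals $L_K$. For $a\neq a'$ we have $[X_a,Y_{a'}]=0$. Moreover $[[X_a,X_{a'}],[Y_a,Y_{a'}]]$ is a graded ideal of $L_K$ which meets $V\otimes K$ trivially, so it is zero.

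The rest of the argument is multilinear. We write it for even elements; the general case follows by the sign rule. Let $x\in X_a$, $y\in Y_a$, $x'\in X_{a'}$, $y'\in Y_{a'}$, and put $g=[x,y]$, $g'=[x',y']$. Then
\[
0=[[x,x'],[y,y']]=-[x,[g',y]]-[x',[g,y']].
\]
Hence there are bilinear maps $\mu_a:L_K\times L_K\to L_K$ with $[x,[g',y]]=\mu_a(g',[x,y])$, and $\mu_a(g',g)=-\mu_{a'}(g,g')$ for $a\neq a'$. Since there are three indices, the $\mu_a$ are all equal and skew-symmetric.

Thus the actions of $L_K$ on the two factors of $X_1\otimes Y_1$ descend to commuting representations $\rho_1,\rho_2$ on $L_K$, namely $\rho_2(h)=\mu_1(h,\cdot)$ and $\rho_1=\ad-\rho_2$. Both satisfy $\rho_i(h)g=-\rho_i(g)h$. Put $\Theta(h,k)=\rho_1(h)\rho_2(k)$. Then $\Theta(h,k)g$ is skew in $(k,g)$ and in $(h,g)$, hence in $(h,k)$.

Taking the commutator with $\rho_1(l)$, we see that $\Theta([l,h],k)$ is totally skew in $l,h,k$. Therefore $\Theta([m,[l,h]],k)$ is skew in $(m,k)$ and, by taking another commutator, in $l,h,k$. So it is skew in $m,l,h$, and it vanishes by the Jacobi identity. Since $L_K$ is perfect, $\Theta=0$. This contradicts $[[e,x_1],[e',y_1]]\neq0$.
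\end{proof}

\begin{lemma}\label{square}
If $r_b$ is unbounded for some $b$, then $L$ has exponential growth.
\end{lemma}
\begin{proof}
Enlarging $c$, we may assume that $r=r_c$ is unbounded. All constants below are independent of $N$. Let $B$ be as in Lemma~\ref{three}, and let $N$ be such that $r(N)$ is large.

There is a homogeneous $\xi\in V^*$ for which the form $\xi([x,y])$ on $L_N\times L$ has rank at least $r(N)/\dim V$. Since $L=[V^+,L]$, there are homogeneous $e,e'\in V^+$ for which the form
\[
\xi([[e,x],[e',y]]),\qquad x\in L_{N-\deg e},
\]
has rank at least $r(N)/(\dim V)^3$. Here $y$ runs over a single component of $L$. For such $x,y$ the space $[Bx,By]$ lies in a fixed $V_{b'}$. Put $B'=B+V_{b'}B$.

We choose homogeneous pairs $(x_a,y_a)$ on which this form is nonzero, one after another, so that $[Bx_a,B'y_{a'}]=0$ for $a\neq a'$. Each earlier pair imposes a bounded number of linear conditions on the next $x$ and $y$. So we obtain $q\geq\varepsilon_1r(N)$ pairs, with a constant $\varepsilon_1>0$.

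By Lemma~\ref{three}, every three indices contain a pair $P=\{a,a'\}$ for which there are $z_P,w_P$ as in that lemma. Hence there are at least $q(q-1)/6$ such $P$. If $P\neq P'$, then $[z_P,w_{P'}]=0$. Indeed, let $a\in P\setminus P'$, $x\in Bx_a$ and $x'\in Bx_{a'}$. Then $x$ commutes with $w_{P'}$, and also with $[x',w_{P'}]\in\sum_{i\in P'}B'y_i$.

The degrees of the $z_P$ lie within a constant $b''$ of $2N$, so a fixed proportion of them coincide. Thus there is $\varepsilon>0$ such that, whenever $r(N)$ is large,
\[
r(N')\geq\varepsilon\,r(N)^2\quad\text{for some }N'\text{ with }|N'-2N|\leq b''.
\]
Start with $N_0$ such that $r(N_0)$ is large and at least $2/\varepsilon$, and iterate. We get $N_k$ with $|N_k|\leq2^k(|N_0|+b'')$ and $\varepsilon\dim L_{N_k}\geq\varepsilon\,r(N_k)\geq2^{2^k}$.
\end{proof}

\subsection{Bounded rank}

\begin{lemma}\label{stair}
Let $q\geq2$, and suppose that $0\neq m\in L_N$ commutes with all $L_l$ such that $|l+N|<qc$. After possibly reversing the grading (and so the sign of $N$), there are integers $-N=l_0<l_1<\dots<l_q$ with $l_a-l_{a-1}\leq c$, and homogeneous elements $x_a$ and $y_a\in L_{l_a}$, $1\leq a\leq q$, such that
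\[
[x_a,L_l]=0\ \text{ for }-N<l<l_a,\qquad[x_a,y_a]\neq0,\qquad0\leq\deg[x_a,y_a]<c .
\]
\end{lemma}
\begin{proof}
Say that a homogeneous $x$ has \emph{type} $(l',l)$ if it commutes with $L_k$ for $l'<k<l$, but not with $L_l$. We may assume that $m$ is homogeneous. It is not central, so up to reversal it has type $(-N-j,-N+j)$ for some $j\geq qc$.

Let $x$ have type $(l',l)$ with $l-l'>c$, and let $[x,y]\neq0$ with $y\in L_l$. By Lemma~\ref{window}(c), the following two moves are possible, each with some $1\leq i\leq c$.
\begin{enumerate}
\item Choose $f\in L_{-i}$ with $[f,[x,y]]\neq0$. Since $[x,[f,y]]=0$, the element $[f,x]$ has type $(l'+i,l)$.
\item Choose $e\in L_i$ and $y'\in L_{l-i}$ with $[x,[e,y']]\neq0$. Since $[x,y']=0$, the element $[e,x]$ has type $(l',l-i)$.
\end{enumerate}
The first move lowers $\deg x+l$ by $i$, and the second preserves it. Starting with $m$, apply the first move until $0\leq\deg x+l<c$. The total decrease is at most $j$, so the result has type $(-N,-N+j)$. Now apply the second move until $l\leq-N+c$, and keep the last $q$ elements of this sequence.
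\end{proof}

\begin{corollary}\label{deep}
There are homogeneous $x,y$ with $0\neq[x,y]\in V_{2c}$ and $|\deg x|$ arbitrarily large. Moreover, $L$ has no proper graded subalgebra of finite codimension.
\end{corollary}
\begin{proof}
Take $0\neq m\in L_N$ with $|N|$ large. Either $x=m$ will do, or Lemma~\ref{stair} applies with $q=2$. If $\p$ were such a subalgebra, then each $\p^{j+1}$ would contain one of these $x$. So $\p^j\cap V_{2c}\neq0$ for all $j$, which contradicts $\cap_j\p^j=0$.
\end{proof}

\begin{lemma}\label{bddrank}
If every $r_b$ is bounded, then $\dim L_n$ is bounded.
\end{lemma}
\begin{proof}
We first show that there is a constant $b\geq c$ with the following property. If $x,y$ and $g\in V$ are homogeneous, $g\neq0$ and $0\neq[x,y]\in V$, then there are homogeneous $x',y'$ such that
\begin{equation}\label{aux}
|\deg y'-\deg y|\leq b,\qquad[x',[g,y']]\neq0,\qquad-b\leq\deg[x',[g,y']]<0 .
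\end{equation}
By \eqref{gen} there is $\ell\geq1$, independent of $g$, with $\ad V\subset B_\ell(\ad g)B_\ell$. Hence $L=[V^+,L]=B_\ell[g,L]$. Apply elements of $V^-$ to $[x,y]$, keeping it nonzero, until its degree drops below $-\ell c$. By the Leibniz rule we get a nonzero bracket $[x_1,y_1]$ of that degree, with $\deg y_1-\deg y$ bounded. We may replace $y_1$ by an element $u[g,y']$ with $u\in B_\ell$. Now $[x_1,u[g,y']]\in B_\ell[B_\ell x_1,[g,y']]$ gives \eqref{aux}.

Suppose that $\dim L_n$ is unbounded, and let $q$ be large. Since $r_{qc}$ is bounded, Lemma~\ref{stair} applies for some $N$. Put $d=l_q+N\geq q$ and $g_a=[x_a,y_a]$. Consider the indices $a$ with $l_a+N>2d/3$; there are at least $d/(3c)$ of them. For each, choose a pair $(x_i,y_i)$ such that $l_i+N$ is within $c$ of $7d/6-(l_a+N)$. Apply \eqref{aux} to this pair and $g=g_a$, obtaining $x'_a,y'_a$. Since $q$ is large, $0<\deg y'_a+N<2d/3$.

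Put $z_a=[x_a,x'_a]$ and $w_a=[y_a,y'_a]$. Then $\deg w_a$ is within $b+c$ of $-2N+7d/6$, and $-b\leq\deg z_a+\deg w_a<0$. Keeping a fixed proportion of the indices, we may assume that $\deg z_a$ and $\deg w_a$ do not depend on $a$. For two such indices,
\[
[z_a,w_{a'}]=[x_a,[x'_a,w_{a'}]]\pm[x'_a,[x_a,w_{a'}]].
\]
The degree of $[x'_a,w_{a'}]$ lies strictly between $l_a-b-c$ and $l_a$, so the first term is zero. Since $[x_a,y'_{a'}]=0$, the second term is $\pm[x'_a,[[x_a,y_{a'}],y'_{a'}]]$. This is zero for $a'<a$ and nonzero for $a'=a$. So $r_b(\deg z_a)$ is at least a fixed positive multiple of $q$, which is a contradiction.
\end{proof}

Lemmas~\ref{square} and \ref{bddrank} give the following.

\begin{theorem}\label{gap}
A finitely generated two-sided graded simple Lie superalgebra has either exponential growth or components of bounded dimension.
\end{theorem}

\section{Realization by differential operators}\label{sdiff}

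In this section we assume in addition that $\dim L_n$ is bounded. For a graded module $M$ and $u\in U_0$, put $f_u(k)=\tr(u|M_k)$. We say that $u$ has \emph{order} at most $m$ if it is a linear combination of elements $\epsilon^ax_1\cdots x_i$ with $i\leq m$ and $x_j\in L$.

\subsection{A module with quasi-polynomial traces}

\begin{lemma}\label{periodic}
There are an algebraically closed field $K\supset\C$ of the cardinality of $\C$, a graded simple $L_K$-module $M$ with finite-dimensional components, an integer $p>0$ and $\sigma\in\Aut(K/\C)$, such that $M[p]$ is isomorphic to the $\sigma$-twist of $M$. Moreover, the field $F$ generated over $\C$ by all $f_u(k)$, $u\in U_0$, is generated by finitely many of them.
\end{lemma}
\begin{proof}
Fix an interval $J$ with $|J|=2c$. The windows $L_{N+J}$ are nonzero simple modules of bounded dimension over the finitely generated algebra $A_J$. Let $T\subset\C^{\Z}$ be the algebra generated by the functions $N\mapsto\tr(a|L_{N+J})$, $a\in A_J$. It is finitely generated, because the traces of words in finitely many matrices of a given size generate a finitely generated algebra \cite{P76}.

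For an ultrafilter $\omega$ on $\Z$, let $K_\omega$ be the ultrapower of $\C$, and let $M_\omega$ be the graded module whose $k$-th component is the ultraproduct of the spaces $L_{N+k}$. Each $\End L_{N+J}$ is spanned by words of bounded length in the generators of $A_J$. Hence every window of $M_\omega$ of length $|J|$ is simple. Adjacent windows have nonzero intersection by Lemma~\ref{window}(b), so $M_\omega$ is graded simple.

Let $P_\omega$ be the kernel of $T\to K_\omega$, and let $F_\omega\subset K_\omega$ be the fraction field of $T/P_\omega$. An automorphism of $K_\omega/F_\omega$ fixes the character of one window, hence the isomorphism class of $M_\omega$, hence all its traces. So $F_\omega$ is the field generated by all traces of $M_\omega$. Translating $\omega$ only shifts the grading of $M_\omega$. Therefore $\dim T/P_{\omega+j}$ does not depend on $j$.

The prime ideals of $\C^\Z$ correspond to ultrafilters, so every minimal prime of $T$ is of the form $P_\omega$. Choose $\omega$ with $\dim T/P_\omega=\dim T$. Then all $P_{\omega+j}$ are minimal primes, and there are only finitely many of these. After translating $\omega$, we have $P_\omega=P_{\omega+p}$ for some $p>0$. This gives an automorphism of $F_\omega$ taking the character of the window $J$ of $M_\omega$ to that of the window $p+J$. Extend it to $K_\omega$.
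\end{proof}

\begin{lemma}\label{traces}
There are a graded simple $L$-module $M$ and integers $p,\kappa>0$ such that $\dim M_k$ is finite and $p$-periodic, and the following holds. If $u\in U_0$ has order at most $m$, then on each residue class modulo $p$ the function $f_u$ is a polynomial of degree at most $\kappa(m+1)$.
\end{lemma}
\begin{proof}
Take $M$ from Lemma~\ref{periodic}, so that $f_u(k+p)=\sigma f_u(k)$. We may replace $(\sigma,p)$ by $(\sigma^e,ep)$ at any time.

We first treat the subalgebra $U^0$ generated by $L_0$ and $\epsilon$. Let $\h$ be a Cartan subalgebra of the even part of $L_0$, and let $\lambda:\h\to K$ be a generalized weight of $M$. Since $M$ is graded simple, all its weights lie in $\lambda+\h^*$, where $\h^*=\Hom(\h,\C)$. Taking traces, we see that $R=\C[\lambda(\h)]\subset F$. Also $\sigma\lambda=\lambda+\delta$ for some $\delta\in\h^*$.

The superalgebra $L_0$ has a basis consisting of elements of $\h$, elements of nonzero weight, and odd elements of weight zero. On $M_k$ the second kind are nilpotent, and the square of an element of the third kind lies in $\h$. So each basis element satisfies a monic equation over $R$. By the Poincar\'e--Birkhoff--Witt theorem, the image of $R\otimes U^0$ in $\End M_k$ is a finitely generated $R$-module. Consequently, for $u\in U^0$ of order at most $m$, the trace $f_u(k)$ is integral over $R$. It is also a combination of finitely many fixed traces, whose coefficients are polynomials in $\lambda$ of degree $O(m)$.

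Let $F_1$ be the algebraic closure of the fraction field of $R$ in $F$; it is a finite extension. If $\delta=0$, then a power of $\sigma$ is trivial on $F_1$, and these $f_u$ are periodic. If $\delta\neq0$, then $R=R_0[s]$, where $\sigma$ is trivial on $R_0$ and $\sigma s-s\in\C^\times$. We may assume that $\sigma$ is trivial on the algebraic closure $k_1$ of the fraction field of $R_0$ in $F$. The finitely many branch points of $F_1/k_1(s)$ are permuted by a nonzero translation of $s$. So this cover is unramified over the affine line, and $F_1=k_1(s)$. Thus $f_u(k)\in k_1[s]$, with degree $O(m)$. In both cases the assertion holds for $u\in U^0$.

Now let $u=\epsilon^ax_1\cdots x_m\in U_0$, where the $x_i$ are homogeneous and not all of degree zero. Modulo terms of lower order, we may assume that $n=\deg x_1\neq0$. Moving $x_1$ around the trace gives
\[
f_u(k)=\pm f_u(k-n)+f_{u'}(k-n),
\]
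with $u'$ of order less than $m$. By induction, every $f_u$ is a quasi-polynomial of degree $O(m+1)$, with a period that may depend on $u$.

Choose $p$ to be a common period for the finitely many traces generating $F$. Then $j\mapsto\sigma^ja$ is a rational function of $j$ for every $a\in F$. A quasi-polynomial which is rational is a polynomial, so $p$ works for all $u$.

Finally, $L$ is defined over a countable subfield of $\C$, and $K\cong\C$ over this subfield. So we may regard $M$ as an $L$-module.
\end{proof}

\subsection{Operators of bounded order}

Let $\mathcal{D}=\oplus_{j\in\Z}t^j\C[s]$, with $st=t(s+1)$. This is the algebra of differential operators on $\C^\times$, with $s=t\,d/dt$.

\begin{proposition}\label{diffop}
There is a faithful representation $X\mapsto(X_{ab})$ of $L$ by finite matrices over $\mathcal{D}$, and there are integers $p,\kappa,n_a$, such that for homogeneous $X$
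\[
X_{ab}=t^j\phi(s),\qquad jp=\deg X+n_b-n_a,\qquad\deg\phi\leq\kappa .
\]
\end{proposition}
\begin{proof}
Take $M$ and $p$ from Lemma~\ref{traces}. We consider graded operators on $M$, and identify two of them if they agree on $M_k$ for $k\gg0$. Let $s$ act on $M_k$ by $k/p$, and let $\pi_i$ be the projection onto the degrees congruent to $i$ modulo $p$. Let $\mathcal{E}$ be the algebra generated by $U$, the $\pi_i$ and $s$. Let $Q$ be the algebra generated by $\mathcal{E}$ and $\C(s)$.

Choose $u_a\in U_n$ and $u'_a\in U_{-n}$ which give dual bases of $\Hom(M_i,M_{i+n})$ and $\Hom(M_{i+n},M_i)$. The determinant of $(f_{u'_au_b}(k))$ is a nonzero polynomial on $i+p\Z$. Hence the $u_a$ give a basis of $\Hom(M_k,M_{k+n})$ for large $k\equiv i$. By Cramer's rule they also give a $\C(s)$-basis of $Q_n\pi_i$.

In particular, if $M_i\neq0$, then $Q_0\pi_i$ is central simple over $\C(s)$. By Tsen's theorem it contains an idempotent $e$ which has rank one on $M_k$ for large $k\equiv i$. It follows that $eQe=\oplus_jt^j\C(s)$, where $t$ is any nonzero element of $eQ_pe$.

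Consider the subalgebra $\mathcal{B}=\C[s]e+(\mathcal{E}\cap eQe)$. Its degree zero part is $\C[s]e$, because traces are polynomials. Its components of degree $jp$ are all nonzero. So they have the form $t^j\beta_j\C[s]$ with $\beta_j\in\C(s)^\times$. For $\alpha\in\C$ put $v(\alpha,\alpha+j)=\operatorname{ord}_\alpha\beta_j$. Since $\mathcal{B}$ is an algebra, $v$ satisfies the triangle inequality. Choose a point $o$ in each coset of $\Z$, and put $G(\alpha)=v(o,\alpha)$. Then
\[
G(\alpha+j)-G(\alpha)\leq v(\alpha,\alpha+j).
\]
Taking $j=\pm1$, we find that $G(\alpha+1)=G(\alpha)$ for all but finitely many $\alpha$. Replace $t$ by $t\prod_\alpha(s-\alpha)^{G(\alpha+1)-G(\alpha)}$. The displayed inequality then says that $\mathcal{B}\subset\mathcal{D}\subset eQe$.

Put $\Lambda=(\mathcal{E}\cap Qe)\mathcal{D}$. This is a graded left $\mathcal{E}$-module and right $\mathcal{D}$-module, and $w\Lambda\subset\mathcal{D}$ for $w\in\mathcal{E}\cap eQ$. So each $\Lambda_n$ is a finitely generated $\C[s]$-lattice in $Q_ne$, and $\Lambda_{n+p}=\Lambda_nt$. Thus $\Lambda$ has a finite $\mathcal{D}$-basis consisting of elements $v_a\in\Lambda_{n_a}$. Let $w_a\in eQ$ be the dual basis, and put $X_{ab}=w_aXv_b\in\mathcal{D}$. This representation is nonzero, since $t\in U_p\C(s)e$. Hence it is faithful.

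It remains to bound $\deg\phi$. Choose a nonzero polynomial $P(s)$ such that all $Pw_a$ and $v_bP$ lie in $\mathcal{E}$. A product of $m$ nonzero factors $PX_{ab}P=Pt^j\phi P$ with $\sum j=0$ equals $\psi(s)e$, where $\deg\psi\geq\sum\deg\phi$. But $\psi$ is the trace of a combination of elements of order $O(m)$, with coefficients of degree $O(m)$ in $s$. So $\sum\deg\phi\leq\kappa m$ for a constant $\kappa$.

This settles the case $j=0$. If $t^j\phi$ and $t^{j'}\phi'$ are nonzero entries with $jj'<0$, we take $|j'|$ copies of the first and $|j|$ copies of the second, and get $|j'|\deg\phi\leq\kappa(|j'|+|j|)$. Since $L$ is two-sided, $|j'|$ can be arbitrarily large. Hence $\deg\phi\leq\kappa$.
\end{proof}

Let $D$ be the derivation of $L$ which acts on $L_n$ by $n$.

\begin{corollary}\label{funct}
The full dual $L^*$ contains subspaces $0\neq C^0\subset C^1\subset\cdots$ such that $\dim C^l=O(l+1)$, $L\cdot C^l\subset C^{l+\kappa}$ and $C^l\circ D\subset C^{l+1}$.
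\end{corollary}
\begin{proof}
Consider the functionals which send a homogeneous $X$, with $X_{ab}=t^j\phi(s)$, to $j^i$ times a given coefficient of $\phi$. Let $C^l$ be spanned by the even and odd parts of those with $i\leq l$. The inclusions follow from $t^j\phi(s)\,t^{j'}\phi'(s)=t^{j+j'}\phi(s+j')\phi'(s)$.
\end{proof}

\section{Vector fields on the supercircle}\label{scircle}
\subsection{The superalgebras $S(D,g)$}

Let $W(1|N)$ be the Lie superalgebra of continuous derivations of $\C[[x]]\otimes\Lambda(\xi_1,\dots,\xi_N)$. It contains the derived algebra $S'(1|N)$ of the divergence-free fields and the contact superalgebra $K(1|N)$ of the form $dx+\sum\xi_id\xi_i$. We also have $E(1|6)\subset K(1|6)$ and $W(1|1)\cong K(1|2)$.

\begin{theorem}[Kac, Fattori--Kac, Cantarini--Kac]\label{cited}
Let $S$ be an infinite-dimensional simple linearly compact Lie superalgebra. Suppose that $\dim S/\p^j=O(j)$ for a proper open subalgebra $\p$.

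\emph{(a) \cite{K98}, \cite[Theorem 2.11]{FK}.} $S$ is isomorphic to $W(1|N)$ with $N\neq1$, $S'(1|N)$ with $N\geq2$, $K(1|N)$ with $N\geq1$, or $E(1|6)$.

\emph{(b) \cite{FK}.} Up to conjugacy, the even surjective continuous derivations of $S$ are $\partial_x$ and, for $S=S'(1|N)$, also $\partial_x+\gamma\sum\xi_i\partial_{\xi_i}$ with $\gamma\in\C$, and $(1+\xi_1\cdots\xi_N)\partial_x$ with $N$ even.

\emph{(c) \cite{CK}.} $\Aut S=\mathcal{U}\rtimes G$. Here $G$ preserves the principal grading (the grading of type $(2|1,1)$ for $S'(1|2)$), and $\mathcal{U}$ is prounipotent and consists of exponentials of derivations of positive degree. The group $G$ is $\C^\times\cdot SO_4$ for $S'(1|2)$, $\C^\times\cdot O_N$ for $K(1|N)$, $\C^\times\cdot SO_6$ for $E(1|6)$, and $GL_1\times GL_N$ otherwise.
\end{theorem}

Let $D$ be a derivation as in (b). Let $g$ be an automorphism of $S$ commuting with $D$, with $g^k=1$, and let $\zeta=e^{2\pi i/k}$. We define
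\[
S(D,g)=\bigoplus_{n\in\Z}\{a\in S\mid Da=na,\ ga=\zeta^na\}.
\]
In suitable coordinates on the ambient $W(1|N)$ we have $D=\partial_x$. Then $W(1|N)=\C[[x]]\otimes E$, where $E=\ker D$ is finite-dimensional, and the $n$-eigenspace of $D$ is $e^{nx}E$. On the span of these eigenspaces, the continuous functionals are exactly the maps $e^{nx}w\mapsto P(n)(w)$ with $P\in E^*[n]$.

\begin{lemma}\label{stringy}
Let $\bar L=S(D,g)$.

\emph{(a)} A nonzero graded subspace $I\subset\bar L$ which is normalized by all but finitely many $\bar L_n$ has finite codimension and contains $[\bar L,\bar L]$.

\emph{(b)} $[\bar L,\bar L]$ is graded simple and is isomorphic to a stringy superalgebra. Every stringy superalgebra arises in this way.
\end{lemma}
\begin{proof}
(a) For $\lambda\in\C$, the operator $D-\lambda$ is the sum of the surjective operator $\ad\partial_x$, of negative degree, and of terms of non-negative degree. So it is surjective. The continuous dual $S^*$ is therefore a torsion-free finitely generated $\C[D]$-module, and its $g$-eigenspaces are free. Hence, on each residue class modulo $k$, the space $\bar L_n$ has a basis $a_i(n)$ depending polynomially on $n$. Also, the sum of all but finitely many $\bar L_n$ is dense in $S$. So the closure of $I$ is an ideal, and $I$ and $[\bar L,I]$ are dense.

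For $y\in I_m$, the polynomial section $n\mapsto[a_i(n-m),y]$ takes values in $I$ for large $|n|$. On each residue class these sections have full rank over $\C(n)$, since otherwise a nonzero $g$-eigenvector in $S^*$ would vanish on $[\bar L,I]$. Thus $I_n=\bar L_n$ for large $|n|$. Finally, $[a_i(m+l),a_j(n-l)]$ is a polynomial in $l\in k\Z$ which lies in $I_{m+n}$ for large $l$. So it lies in $I$ for $l=0$.

(b) Graded simplicity follows from (a). Put $D$ in normal form. An automorphism commuting with $D$ fixes its leading term $\partial_x$ and its class in $\Der S/S$. It follows that the centralizer of $D$ in $\Aut S$ is the semidirect product of a prounipotent group and the centralizer $H$ of $D$ in $G$. So we may assume that $g\in H$. The group $H$ is $GL_N$, $SL_N$, $SO_6$, $O_N$, or the centralizer in $SO_4$ of an element of one of the two summands $\mathfrak{sl}_2$. All of these except $O_N$ are connected.

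\noindent\textbf{Case 1:} $g$ lies in a torus of $H$. Then $g=\exp(2\pi i\,h/k)$, where $h$ is a semisimple derivation with integer eigenvalues which commutes with $D$. The derivation $D'=(D-h)/k$ is surjective, and $\bar L$ is the sum of its eigenspaces with integer eigenvalues. Put $D'$ in normal form, choose coordinates in which it becomes $\partial_x$, and set $t=e^x$. Then $\bar L$ consists of the derivations of $\mathcal{O}_N$ which lie in $S$. We get $\Der\mathcal{O}_N$, the first contact form and $CK_6$. For $S=S'(1|N)$ we get an ideal of codimension at most one in the superalgebra preserving one of the listed volume forms.

\noindent\textbf{Case 2:} $S=K(1|N)$ and $\det g=-1$. We may assume that $g=g_0\exp(2\pi i\,h/k)$, where $g_0$ changes the sign of $\xi_N$ and $h\in\mathfrak{so}_{N-1}$. Now $\bar L$ is spanned by the eigenvectors of $D'=(\partial_x-h)/k$ with eigenvalue in $\Z$ and $g_0=1$, and those with eigenvalue in $\frac12+\Z$ and $g_0=-1$. The contact transformation generated by $xh$ and a dilation commute with $g_0$ and take $D'$ to $\partial_x$. With $t=e^x$ and $\theta_N=e^{x/2}\xi_N$, we get the second contact form.
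\end{proof}

\subsection{Identification}

\begin{theorem}\label{bounded}
A finitely generated two-sided graded simple Lie superalgebra $L$ with bounded components is a twisted loop superalgebra, or is isomorphic, with its grading, to the derived algebra of some $S(D,g)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{loop} we may assume that $L$ is simple.

\noindent\textbf{Step 1: the completion.} In the notation of Corollary~\ref{funct}, the stabilizer of a nonzero even or odd $\chi\in C^0$ is a proper subalgebra whose annihilator lies in $C^\kappa$. Let $\p$ be a maximal subalgebra containing it. Then $(\p^j)^\perp\subset C^{\kappa(j+1)}$. So $S=\varprojlim L/\p^j$ is linearly compact, contains $L$ as a dense subalgebra, and $\dim L/\p^j=O(j)$.

Let $I$ be a nonzero closed ideal of $S$. By maximality, $I+\bar\p=S$, where the bar denotes closure. So each $I+\bar\p^j$ is an open ideal, and it equals $S$ because $L$ is simple and infinite-dimensional. Hence $I=S$, and Theorem~\ref{cited} applies to $S$.

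\noindent\textbf{Step 2: the derivation.} Consider the homomorphisms
\[
L\to S\otimes\C[z]/(z^{m+1}),\qquad a\mapsto\sum_iz^iD^ia/i!\,.
\]
For $m=1$, the closure of the image meets $zS$ in a closed ideal. Suppose that this ideal is $zS$. Since $S$ is simple, the image is then dense for every $m$. So the sum of the spaces $(\p^m)^\perp\circ D^i$, $0\leq i\leq m$, is direct. Its dimension is at least $(m+1)^2$, and it lies in $C^{\kappa(m+1)+m}$. This is impossible for large $m$. So the ideal is zero, which means that $D$ extends to a continuous derivation of $S$.

This derivation is surjective. Otherwise some nonzero even or odd $\chi\in S^*$ would vanish on all $L_n$ with $n\neq0$. Its stabilizer in $L$ would be a proper graded subalgebra of finite codimension, contrary to Corollary~\ref{deep}. So we may choose coordinates in which $L_n\subset e^{nx}E$.

\noindent\textbf{Step 3: the automorphism.} Reduction modulo the odd variables maps the even part of $S$ onto $W(1|0)$. Since $L$ is dense, it contains an even element $T\in L_p$, $p\neq0$, with nonzero reduction. We normalize $T$ so that its reduction is $e^{px}\partial_x$.

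For $j\in\Z/p$, let $S^j$ be the closure of $\sum_{n\equiv j}L_n$. The external direct sum $\hat S=\oplus_jS^j$ is a $\Z/p$-graded Lie superalgebra. The maps $(a_j)\mapsto\sum\eta^ja_j$, for $\eta^p=1$, make it a subdirect product of copies of $S$. So $\hat S$ is a direct product of copies of $S$, which the $p$-th roots of unity permute transitively. The stabilizer of a factor is generated by some $\zeta=e^{2\pi i/k}$, and it acts on $S$ by an automorphism $g$. By Frobenius reciprocity, $S^j$ is the whole $\zeta^j$-eigenspace of $g$. Thus $g$ commutes with $D$, and $L\subset\bar L=S(D,g)$, where $\bar L_n=S^{\bar n}\cap e^{nx}E$.

\noindent\textbf{Step 4: $L$ is an ideal of $\bar L$.} Identify each $e^{lx}E$ with $E$. For $X=e^{nx}w$, the map $\ad X:e^{lx}E\to e^{(l+n)x}E$ is given by a matrix which is linear in $w$ and affine in $(n,l)$. For $X=T$ this matrix is $lu+u_1$, where $u$ is multiplication by the coefficient of $e^{px}\partial_x$ in $T$, and so is unipotent. Thus $\ad T$ is invertible for large $|l|$. Since $\dim L_l$ is bounded, $\ad T$ maps $L_l$ onto $L_{l+p}$ for large $|l|$.

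Fix $n_0$. For $X=e^{nx}w$ with $n=n_0+jp$, put
\[
R_X(l)=l^j(\ad T)^{-j}\ad X:\ e^{lx}E\to e^{(l+n_0)x}E .
\]
This is an element of $\End E\otimes\C(l)$. Its first factor $P_j(l)=l^j(\ad T)^{-j}$ satisfies $P_0=1$ and
\[
P_j=P_{j+1}\big(u+l^{-1}(u_1+(n_0+jp)u)\big).
\]
Since $u$ is unipotent, induction on $i$ shows that the coefficient of $l^{-i}$ in $P_j$ is a polynomial in $j\in\Z$. So every coefficient of the expansion of $R_X$ at $l=\infty$ is linear in $w$ and polynomial in $n$.

Let $\psi$ be a $\C(l)$-linear functional which kills $R_X$ for all $X\in L_n$, $n\equiv n_0$. Each Laurent coefficient of $\psi(R_X)$ is a continuous functional of $X$, so it vanishes on $S^{\bar n_0}$. Therefore, for $X\in\bar L_n$, the operator $R_X$ is a $\C(l)$-linear combination of finitely many $R_{X'}$ with $X'\in L$. For large $|l|$ these map $L_l$ into $L_{l+n_0}$. Hence $[X,L_l]\subset L$ for large $|l|$.

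So for homogeneous $X\in\bar L$, the graded subalgebra $\{y\in L\mid[y,X]\in L\}$ has finite codimension. By Corollary~\ref{deep} it is all of $L$. Thus $L$ is an ideal of $\bar L$. Since $L$ is perfect, Lemma~\ref{stringy}(a) gives $L=[\bar L,\bar L]$.
\end{proof}

\section{Finite generation and the classification}\label{sfg}

In this section $L$ is graded simple of subexponential growth. We no longer assume that it is finitely generated.

\subsection{Finite generation}

\begin{proposition}\label{rankzero}
If every even element of $L_0$ acts nilpotently on each $L_n$, then $L$ is finitely generated.
\end{proposition}
\begin{proof}
Choose $b$ with $Z=V_b\neq0$. We have $L=UZ=[L,L]$. So if $c$ is large and $\g$ is the subalgebra generated by $V_c$, then the ideal $I$ of $\g$ generated by $Z$ satisfies $Z\subset[I,I]$. Hence $I$ is perfect, and for some $\ell$ we have in $U(\g)$
\begin{equation}\label{double}
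Z\subset B_\ell ZB_\ell ZB_\ell .
\end{equation}

The $\g$-module $M=L/\g$ vanishes in the degrees $[-c,c]$. By Lemma~\ref{window}(b), each of its graded simple subquotients has a highest or a lowest component. By Engel's theorem $L_0$ acts trivially on this component. So the subquotient is trivial. Consequently, for any interval $J$, an element of $Z$ acting between two degrees in $J$ lies in the radical of the image of the window algebra of $\g$ in $\End M_J$.

Substitute \eqref{double} into itself $k$ times. This expresses a homogeneous $x\in Z$ as a sum of words with $2^k$ letters from $Z$, in which all partial degrees are $O(k)$. So the restriction of $x$ to $M_n$ lies in the $2^k$-th power of that radical, for an interval $J\ni n$ of length $O(k)$. For large $k$ we have $\dim M_J<2^k$. Hence $x$ acts on $M$ by zero.

Thus $[I,L]\subset\g$, and $[I,L]=[[I,I],L]\subset[I,\g]\subset I$. So $I$ is an ideal of $L$, and $L=\g$.
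\end{proof}

\begin{proposition}\label{rankpos}
Suppose that an even $h\in L_0$ has a nonzero eigenvalue on $L$. If $L$ is two-sided, then it is finitely generated.
\end{proposition}
\begin{proof}
Let $L^\times$ be the sum of the generalized eigenspaces of $\ad h$ with nonzero eigenvalues. Then $L^\times+[L^\times,L^\times]$ is a graded ideal, so it equals $L$.

For each $b$, choose $c$ so large that the subalgebra $\g^{(b)}$ generated by $L^\times\cap V_c$ contains $V_b$, and every nonzero homogeneous element of $V_b$ generates an ideal of $\g^{(b)}$ containing $h$. This is possible by \eqref{gen}. An ideal containing $h$ contains the generators. So every proper graded ideal of $\g^{(b)}$ meets $V_b$ trivially, and there is a largest such ideal. The quotient $S^{(b)}$ is finitely generated and graded simple, has subexponential growth, and has the same components as $L$ in the degrees $[-b,b]$.

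Suppose that all $S^{(b)}$ are finite-dimensional. They are simple by Lemma~\ref{loop}. The grading of the semisimple quotient of the even part of $S^{(b)}$ is inner, so the rank of this quotient is at most $\dim L_0$. By the classification in \cite{K77}, this bounds $\dim S^{(b)}$. Then $L$ is finite-dimensional, which is a contradiction.

So we may fix $b$ such that $S=S^{(b)}$ is infinite-dimensional. If possible, we choose $S$ to be two-sided. Let $\g=\g^{(b)}$, and let $c$ be the corresponding integer. Let $\mathcal{M}$ be the set of isomorphism classes of graded simple $\g$-subquotients of $L$ on which $h$ is not locally nilpotent.

Every $M\in\mathcal{M}$ is infinite-dimensional, because its kernel in $\g$ is a proper graded ideal and $\dim S=\infty$. Since $M$ is determined by one component, it is also a subquotient of $S^{(b')}$ for all large $b'$. Only finitely many $M\in\mathcal{M}$ are nonzero somewhere in $[-c,c]$.

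\noindent\textbf{Case 1:} infinitely many $S^{(b')}$ are not two-sided. We may assume that infinitely many are bounded below. Then so is every $M\in\mathcal{M}$. By Lemma~\ref{window}(b), $M$ either meets the degrees $[-c,c]$ or is concentrated in positive degrees. Hence $L^\times$ is bounded below, and so is $L$. This is a contradiction.

\noindent\textbf{Case 2:} $S^{(b')}$ is two-sided for all large $b'$. Then $S$ is two-sided. We claim that so is every $M\in\mathcal{M}$. Suppose that $M$ is, say, bounded below.

By Corollary~\ref{deep} and \eqref{gen}, applied to $S$, there is a constant $d$ such that for arbitrarily large $n$ we can write
\[
h=\sum_i[X_i,Y_i],\qquad|\deg X_i-n|\leq d,\quad|\deg Y_i+n|\leq d,
\]
with homogeneous $X_i,Y_i\in\g$. Here we use that $\g_0\to S_0$ is bijective.

Let $M$ be a subquotient of a two-sided $S^{(b')}$. By Theorems~\ref{gap} and \ref{bounded}, $S^{(b')}$ is a graded subalgebra of a loop superalgebra or of $\oplus_le^{lx}E$. There $\ad X\ad Y$ acts on the component of degree $l$ by a matrix which is polynomial in $l$ of degree at most two. So the operators $X_iY_j$ on $M$, for all $n$, span a finite-dimensional space. They vanish on any given component of $M$ when $n$ is large. Hence they are zero for large $n$. Then $h=\sum\pm Y_iX_i$ on $M$, and $h^2=0$. This contradiction proves the claim.

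By Lemma~\ref{window}(b), every $M\in\mathcal{M}$ therefore meets the degrees $[-c,c]$. So $h$ is locally nilpotent on $L/U(\g)V_c$, that is, $L^\times\subset U(\g)V_c$. Thus $V_c$ generates $L$.
\end{proof}

\subsection{Classification theorem}

\begin{theorem}\label{main}
Let $L$ be a graded simple Lie superalgebra of subexponential growth. If $L$ is not two-sided, then it is finite-dimensional and simple, or it is a superalgebra of polynomial vector fields with simple linearly compact completion. If $L$ is two-sided, then $\dim L_n$ is bounded, and $L$ is a twisted loop superalgebra or is isomorphic to a stringy superalgebra. In all cases $L$ has finite growth.
\end{theorem}
\begin{proof}
The first assertion is Lemma~\ref{depth}. If $L$ is two-sided, then it is finitely generated by Propositions~\ref{rankzero} and \ref{rankpos}. Its components are bounded by Theorem~\ref{gap}. It remains to apply Theorem~\ref{bounded} and Lemma~\ref{stringy}.
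\end{proof}

Conversely, twisted loop superalgebras are graded simple, and so are the stringy superalgebras by Lemma~\ref{stringy}. Theorem~\ref{bounded} also describes the possible gradings in the stringy case: they are those of the superalgebras $S(D,g)$.

\begin{thebibliography}{99}

\bibitem{BKLS} S. Bouarroudj, A. Krutov, D. Leites and I. Shchepochkina, {\it Non-degenerate invariant (super)symmetric bilinear forms on simple Lie (super)algebras}, arXiv:1806.05505.

\bibitem{C02} N. Cantarini, {\it $\Z$-graded Lie superalgebras of infinite depth and finite growth}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf 1} (2002), 545--568.

\bibitem{CK} N. Cantarini and V.G. Kac, {\it Automorphisms and forms of simple infinite-dimensional linearly compact Lie superalgebras}, Int. J. Geom. Methods Mod. Phys. {\bf 3} (2006), arXiv:math/0601292.

\bibitem{CLY} H. Chen, M. Liu and Y. Yang, {\it Finite conformal models and the Kac--van de Leur conjecture}, arXiv:2611.29212.

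\bibitem{ChK} S.-J. Cheng and V.G. Kac, {\it A new $N=6$ superconformal algebra}, Comm. Math. Phys. {\bf 186} (1997), 219--231.

\bibitem{FK} D. Fattori and V.G. Kac, {\it Classification of finite simple Lie conformal superalgebras}, J. Algebra {\bf 258} (2002), 23--59, arXiv:math-ph/0106002.

\bibitem{H10} C. Hoyt, {\it Regular Kac-Moody superalgebras and integrable highest weight modules}, J. Algebra {\bf 324} (2010), arXiv:0810.2650.

\bibitem{HS07} C. Hoyt and V. Serganova, {\it Classification of finite-growth general Kac-Moody superalgebras}, Comm. Algebra {\bf 35} (2007), 851--874.

\bibitem{K68} V.G. Kac, {\it Simple irreducible graded Lie algebras of finite growth}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 32} (1968), 1323--1367.

\bibitem{K77} V.G. Kac, {\it Lie superalgebras}, Adv. Math. {\bf 26} (1977), 8--96.

\bibitem{K78} V.G. Kac, {\it Infinite-dimensional algebras, Dedekind's $\eta$-function, classical M\"obius function and the very strange formula}, Adv. Math. {\bf 30} (1978), 85--136.

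\bibitem{K98} V.G. Kac, {\it Classification of infinite-dimensional simple linearly compact Lie superalgebras}, Adv. Math. {\bf 139} (1998), 1--55.

\bibitem{KL89} V.G. Kac and J.W. van de Leur, {\it On classification of superconformal algebras}, Strings '88, World Sci. (1989), 77--106.

\bibitem{KMZ} V.G. Kac, C. Mart\'inez and E. Zelmanov, {\it Graded simple Jordan superalgebras of growth one}, Mem. Amer. Math. Soc. {\bf 150} (2001), no. 711.

\bibitem{LS} D. Leites and I. Shchepochkina, {\it The classification of simple complex Lie superalgebras of polynomial vector fields and their deformations}, arXiv:2406.16760.

\bibitem{MMZ} C. Mart\'inez, O. Mathieu and E. Zelmanov, {\it Cuspidal modules over superconformal algebras of rank $\geq1$}, arXiv:2505.20974.

\bibitem{M86} O. Mathieu, {\it Classification des alg\`ebres de Lie gradu\'ees simples de croissance $\leq1$}, Invent. Math. {\bf 86} (1986), 371--426.

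\bibitem{M92} O. Mathieu, {\it Classification of simple graded Lie algebras of finite growth}, Invent. Math. {\bf 108} (1992), 455--519.

\bibitem{P76} C. Procesi, {\it The invariant theory of $n\times n$ matrices}, Adv. Math. {\bf 19} (1976), 306--381.

\bibitem{L89} J.W. van de Leur, {\it A classification of contragredient Lie superalgebras of finite growth}, Comm. Algebra {\bf 17} (1989), 1815--1841.

\end{thebibliography}

\end{document}
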